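\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\fl{\mathfrak l}\def\fr{\mathfrak r}

\title{Multivariable carpenter theorems and orthonormal unitaries\\ for subfactors of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\subset M$ be an extremal (for instance, irreducible) inclusion of type II$_1$ factors of finite index $d$. We prove that there is an absolute constant $C$ such that every probability vector with entries at least $C/d$ is the conditional expectation onto $N$ of a partition of the identity of $M$. No positive entry below $1/d$ can occur. It follows that $M$ contains $\lfloor d/C\rfloor$ unitaries that are orthonormal over $N$. This answers, up to an absolute constant, Popa's question of how many unitaries an orthonormal basis can contain. We also obtain exact carpenter and Schur-Horn theorems for commuting tuples in $N$.
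\end{abstract}

\tableofcontents

\section{Introduction}

A special case of the Schur-Horn theorem says that every hermitian matrix is unitarily equivalent to one with constant diagonal. The Fourier matrix does this for all diagonal matrices at once. Massey and Ravichandran \cite{MR} proved the corresponding fact in type II$_1$ factors, and derived their multivariable Schur-Horn and carpenter theorems from it.

\begin{theorem}[Scalar diagonals; Massey and Ravichandran]\label{MRthm}
Let $\cA$ be a masa in a type II$_1$ factor and let $(\alpha_1,\dots,\alpha_k)$ be a probability vector. Then there is a partition of the identity into projections $p_1,\dots,p_k$ with $E_\cA(p_i)=\alpha_i1$ for all $i$.
\end{theorem}

The same problem can be posed for the trace preserving expectation $E$ onto a subfactor $N\subset M$ of finite Jones index $d$. Popa \cite{P89} regards $E(p)$ as the dimension of $p$ relative to $N$, and introduced the set $\Lambda(M,N)$ of scalars of the form $E(p)$. He computed it for $d\le4$, and outside a middle interval for $d>4$. For extremal inclusions, C\'aceres \cite{Cac} recently showed that the whole middle interval occurs.

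\begin{theorem}[One projection; Popa, C\'aceres]\label{Cthm}
Let $N\subset M$ be extremal with $4<d<\infty$. Let $a_0=0$, $a_{j+1}=1/(d(1-a_j))$, and let $t$ be the smaller root of $t(1-t)=1/d$. Then
\[\Lambda(M,N)=\{a_j:j\ge0\}\cup[t,1-t]\cup\{1-a_j:j\ge0\}.\]
\end{theorem}

Much less is known about several projections.

\begin{definition}
Let $\Lambda_k(M,N)$ be the set of $(\alpha_1,\dots,\alpha_k)$ for which some partition of the identity in $M$ satisfies $E(p_i)=\alpha_i1$. Let $\nu(M,N)$ be the largest number of unitaries $u_i\in M$ with $E(u_i^*u_j)=\delta_{ij}1$.
\end{definition}

Such a family of unitaries always extends to an orthonormal Pimsner-Popa basis. Popa \cite[\S\S3.4--3.5]{P19} asked how sets like $\Lambda_k(M,N)$ depend on the inclusion, and how many unitaries an orthonormal basis can contain. Both questions are listed as open in \cite[\S6]{Cac}. Bases of unitaries are known for inclusions with additional structure, such as regular subfactors and certain subfactors of depth two; see \cite{BG,CKP} and the account in \cite{BGGP}. For a general irreducible subfactor with $d>4$, the best bound we know of is $\nu(M,N)\ge2$, however large the index. It comes from the value $1/2$ in Theorem \ref{Cthm}. Before \cite{Cac}, even this was open for subfactors with principal graph $A_\infty$.

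Our main result is the following (see section \ref{sec:corner} for its proof).

\begin{theorem}[The multivariable carpenter theorem for subfactors]\label{main}
There is an absolute constant $C$ with the following property. Let $N\subset M$ be an extremal inclusion of type II$_1$ factors of index $d<\infty$. Let $A_1,\dots,A_k\in N$ be commuting positive operators with sum $1$ and with spectra in $\{0\}\cup[C/d,1]$. Then there is a partition of the identity $p_1,\dots,p_k$ in $M$ such that
\[E(p_i)=A_i,\qquad 1\le i\le k.\]
In particular, $\Lambda_k(M,N)$ contains every probability vector with entries at least $C/d$.
\end{theorem}

The constant does not depend on $k$. This is what determines the order of $\nu(M,N)$.

\begin{theorem}[The number of orthonormal unitaries]\label{unitaries}
For $N\subset M$ as above and every positive integer $k\le d/C$, there is a unitary $u\in M$ with $u^k=1$ and $E(u^j)=0$ for $0<j<k$. Consequently,
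\[\lfloor d/C\rfloor\le\nu(M,N)\le d.\]
\end{theorem}

We do not find the best constant. In particular, we do not decide Popa's further question of whether $\nu(M,N)=d$ when $d$ is an integer.

\begin{remark}[Notation]
Throughout, $N\subset M$ is extremal, $\tau$ is the trace, and $\lambda=1/d<1$. Compressing by a projection of $N$ preserves the index and extremality. We write $M_1=\langle M,e_N\rangle$, and fix a finite basis $(m_\mu)$, so that $\sum m_\mu e_Nm_\mu^*=1$ \cite{PP}. The expectation onto the finite dimensional algebra $N'\cap M$ is $E'$. We fix a free ultrafilter $\omega$ on $\mathbb N$, and use the same symbol for a map and its extension to ultrapowers. Besides the operator norm we use the norm
\[\tn{x}=\max\{\|E(xx^*)\|,\|E'(xx^*)\|\}^{1/2}.\]
Note that $\|E(xy^*)\|\le\tn x\,\tn y$, and that $\|hx\|_2\le\tn x\,\|h\|_2$ for $h\in L^2(N^\omega)$. Finally, $O(\varepsilon)$ stands for an operator or a scalar of norm at most an absolute constant times $\varepsilon$.
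\end{remark}

\subsection{Obstructions to a carpenter theorem for subfactors}\label{obs}

The Pimsner-Popa inequality $E(p)\ge\lambda p$ shows that a non-zero entry of a vector in $\Lambda_k(M,N)$ is at least $1/d$. So the threshold in Theorem \ref{main} is optimal up to the value of $C$. One cannot take $C=1$, since by Theorem \ref{Cthm} no entry lies strictly between $1/d$ and $1/(d-1)$.

Extremality cannot be dropped. There are locally trivial subfactors of every index $d>4$, and for these $\Lambda(M,N)$ misses $(t,1-t)$ \cite[Theorem 5.3]{P89}.

There is also an obstruction to the method of \cite{MR}. The idea there is to rotate two corners against each other, so that the problem is solved exactly on one corner and a problem of the same kind remains on a smaller one. These partial solutions converge strongly. The off-diagonal blocks created by the rotations do no harm, because the expectation onto a masa kills them. The expectation onto a subfactor does not. We keep this scheme, and most of our work goes into building rotations whose off-diagonal blocks have expectation exactly zero.

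\subsection{Outline of the paper}

Section \ref{sec:free} contains estimates for free semicircular elements of $M^\omega$. They rest on Popa's independence theorem \cite{P14} and on the trace of his symmetric enveloping algebra \cite{P99}.

In section \ref{sec:rank} we show that a suitable solution of a convex problem in $M^\omega$ gives an exact solution in $M$ of almost the same rank. Counting dimensions with the symmetric enveloping trace at a Borwein-Preiss minimizer is an idea of C\'aceres \cite{Cac}. Our count is a variant of the rank bounds for extreme points of Akemann and Anderson, Barvinok, and Pataki \cite{AA,Bar,Pat}.

Section \ref{sec:main} gives the inductive step and proves the theorems. The solutions in $M^\omega$ are built from steps that are invisible to first order and reduce the error to second order, in the spirit of Nash \cite{Nash} and of Lovett and Meka \cite{LM}.

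\section{Free semicircular elements in extremal subfactors}\label{sec:free}

Let $M_\infty$ be the enveloping factor of the Jones tower, $A=N'\cap M_\infty$ and $B=M'\cap M_\infty$. For $y\in M^\omega$ and $X\in M_\infty^\omega$ we have $E_B(y)=\tau(y)$ and $E_B(yX)=E_B(Xy)$. Extremality gives $E_B(e_N)=\lambda$ \cite[Corollary 4.5]{PP}. The Jones projections generate a II$_1$ factor inside $A$ \cite{J}, so there are finitely many $w_l=w_le_N\in A$ with $\sum w_lw_l^*=1$. Then
\begin{equation}\label{w}
E(y)=\sum_l w_l\,y\,w_l^*,\qquad y\in M^\omega.
\end{equation}

\begin{definition}
A \emph{base} is a von Neumann subalgebra $\cP\subset M_\infty^\omega$ with separable predual that contains $e_N$, the $m_\mu$, the $w_l$ and $N'\cap M$, and is invariant under the expectations onto $M^\omega$, $M_1^\omega$ and $B^\omega$. Put $M_\cP=\cP\cap M^\omega$. A standard semicircular element $z\in M^\omega$ is \emph{fresh} over $\cP$ if it is free from $\cP$ with amalgamation over $B^\omega$. A sequence $z_1,z_2,\dots$ is fresh if each $z_j$ is fresh over a base containing $\cP$ and the earlier terms.
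\end{definition}

Every countable set lies in a base. Popa's theorem \cite{P14} states that if $Q$ is a subalgebra of a II$_1$ factor $R$ with $Q\nprec_RQ'\cap R$, then for each separable subspace of $R^\omega\ominus(Q'\cap R)^\omega$ there is a diffuse abelian subalgebra of $Q^\omega$ free from it relative to $(Q'\cap R)^\omega$. It applies to $M\subset M_\infty$, since $E_B$ has finite rank on each factor of the tower. So fresh elements exist.

We recall the Fock space description \cite{Sh}. For a fresh sequence, $L^2(W^*(\cP,z_1,z_2,\dots))$ is the full Fock space over $\cP$, and
\[z_j=\ell_j+\ell_j^*,\qquad \ell_i^*X\ell_j=\delta_{ij}E_B(X)\quad(X\in\cP).\]
Suppose that a vector $\xi$ in the closed span of $\cP z_j\cP$ satisfies $\|X\xi\|_2\le a\|X\|_2$ and $\|\xi X\|_2\le a'\|X\|_2$ for all $X\in\cP$. Then $\xi$ is a bounded operator, the sum of an annihilation operator of norm at most $a$ and a creation operator of norm at most $a'$.

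Write $L_y$ and $R_y$ for left and right multiplication on $L^2(M^\omega)$, and $e$ for the projection onto $L^2(N^\omega)$. Let $\cS$ be the $*$-algebra generated by $e$ and the $L_y,R_y$ with $y\in M_\cP$. The following lemma realizes Popa's trace \cite{P99} by a fresh element.

\begin{lemma}\label{trace}
If $z$ is fresh over $\cP$, then $\Tr(T)=\langle Tz,z\rangle$ is a trace on $\cS$. For $a,b\in M_\cP$,
\begin{equation}\label{trvalues}
\Tr(L_aR_b)=\tau(a)\tau(b),\qquad \Tr(eL_aR_b)=\lambda\,\tau(aE'(b)).
\end{equation}
\end{lemma}
\begin{proof}
By Eq. \eqref{w}, each $T\in\cS$ is a finite sum $\xi\mapsto\sum X_j\xi Y_j$, where $X_j$ and $Y_j$ are words in the $w_l,w_l^*$ and the coefficients of $T$. Hence
\begin{equation}\label{trformula}
\Tr(T)=\sum_j\tau\big(E_B(X_j)E_B(Y_j)\big).
\end{equation}
This gives the first formula, and shows that $L_y$ and $R_y$ centralize $\Tr$.

For $a\in A$, the element $b=\sum m_\mu ae_Nm_\mu^*$ lies in $B$ and satisfies $be_N=ae_N$. Therefore $E_B(ae_N)e_N=\lambda ae_N$. For $X\in\cP$ we get
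\[E_\cP(zXE(z))=\sum_lE_B(E_A(X)w_l)w_l^*=\lambda E_A(X).\]
By Eq. \eqref{w}, also $E_\cP(E(z)XE(z))=\lambda E_A(X)$. Since $E_A=E'$ on $M^\omega$, the second formula follows. Moreover $\Tr(Te)=\Tr(eTe)$ for all $T\in\cS$. Taking adjoints, we see that $e$ centralizes $\Tr$.
\end{proof}

Let $\cH\subset L^2(M^\omega)$ be the closure of $\cS z$. It is closed under adjoints. Let $\bar\cS$ be the von Neumann algebra generated by $\cS$ on $\cH$, on which $\Tr$ is a faithful normal trace. By Eq. \eqref{trformula}, enlarging $\cP$ or changing $z$ gives a trace preserving embedding of $\bar\cS$. So norms, inequalities and range projections in matrix algebras over $\bar\cS$ do not depend on these choices. We always compute them there, with a base containing all elements under discussion. The trace of a projection in such a matrix algebra is called the \emph{dimension} of its range.

For $T\in\bar\cS$, let $\fl(T)$ and $\fr(T)$ be the least constants such that
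\[\Tr(L_aTT^*)\le\fl(T)^2\tau(a),\qquad \Tr(R_aTT^*)\le\fr(T)^2\tau(a)\qquad(0\le a\in M_\cP).\]
Both are at most $\|T\|$, and for $y\in M_\cP$ we have
\[\fl(TT')\le\fl(T)\|T'\|,\qquad\fr(TT')\le\fr(T)\|T'\|,\qquad\fl(R_yT)\le\|y\|_2\|T\|.\]

\begin{lemma}\label{khin}
Let $z$ be fresh over $\cP$ and $T\in\bar\cS$. Then $Tz\in M^\omega$, and
\[\|Tz\|\le\fl(T)+\fr(T),\qquad\tn{Tz}\le\fl(T)+\sqrt\lambda\,\|T\|.\]
Let $z_1,\dots,z_J$ be fresh, $T_j\in\cS$, $Y_j=T_jz_j$ and $Z=\sum_j\big(Y_jY_j^*-E_\cP(Y_jY_j^*)\big)$. Then
\[\|Z\|\le3\sqrt J\max_j\|T_j\|^2,\qquad\|E(Z)\|\le3\sqrt J\max_j\big(\fl(T_j)+\sqrt\lambda\,\|T_j\|\big)^2.\]
\end{lemma}
\begin{proof}
Let $Y=Tz$ and $X\in\cP$. With $a=E_{M^\omega}(X^*X)$ we have
\[\|XY\|_2^2=\Tr(L_aTT^*)\le\fl(T)^2\|X\|_2^2,\]
and similarly on the right. This bounds $\|Y\|$, and gives $E'(YY^*)\le\fl(T)^2$. It also gives $\|Xe_NY\|_2\le\fl(T)\|X\|_2$.

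Using the basis and the identity $M_1e_N=Me_N$, write $E_{M_1^\omega}(XX^*)=\sum_\mu x_\mu e_Nx_\mu^*$ with $x_\mu\in M_\cP$. By traciality and Eq. \eqref{trvalues},
\[\|e_NYX\|_2^2=\lambda\sum_\mu\|eR_{x_\mu}Tz\|_2^2\le\lambda^2\|T\|^2\sum_\mu\|x_\mu\|_2^2=\lambda\|T\|^2\|X\|_2^2.\]
This bounds $\|e_NY\|=\|E(YY^*)\|^{1/2}$.

For the last part write $Y_j=v_j+v_j'^*$, where $v_j,v_j'$ are creation operators of norm at most $K=\max\|T_j\|$. Then $Z=\sum_j(v_jv_j^*+v_jv_j'+v_j'^*v_j^*)$. The $v_j$ have orthogonal ranges, so $\|Z\|\le(1+2\sqrt J)K^2$. The same argument applies to the $e_NY_j$.
\end{proof}

We also need estimates for operators in which a fresh element occurs as a coefficient, possibly on both sides. Let $z,z'$ be a fresh pair over $\cP$, and let $\ell$ be the creation operator of $z$. Let $\cH'$ be the closed subspace generated from $z'$ by $e$ and by left and right multiplication by $W^*(M_\cP,z)$. It is the GNS space of $\Tr$ on the algebra of these operators, so inequalities between them may be tested on $\cH'$. By Eq. \eqref{w}, $\cH'$ lies in the closed span of the Fock words that contain $z'$. On that span, $\ell$ and $\ell^*$ commute with right multiplication by $W^*(\cP,z)$.

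\begin{lemma}\label{letter}
For $y\in M_\cP$ and $h\in e\cH'$ we have $\|\ell^*(yh)\|_2\le\sqrt\lambda\,\|y\|\,\|h\|_2$.
\end{lemma}
\begin{proof}
We first show that $\ell^*\cH'\subset L^2(M^\omega)$. Let $\cC$ be the set of $x\in W^*(\cP,z,z')$ such that $x(u,u')\in M^\omega$ whenever $u,u'\in M^\omega$ have the same joint distribution with $\cP$ as $z,z'$. This is a von Neumann subalgebra of $M^\omega$. It contains $M_\cP,z,z'$ and is invariant under $E$ by Eq. \eqref{w}. Thus $\cH'\subset L^2(\cC)$.

For $0<t<1$ let $\Gamma_t$ multiply words of length $n$ by $t^n$. Given $u,u'$ as above, take a fresh sequence $v_1,v_1',v_2,v_2',\dots$ over a base containing $\cP,u,u'$. Then
\[x\big(tu+\sqrt{1-t^2}\,v_j,\ tu'+\sqrt{1-t^2}\,v_j'\big)\longrightarrow(\Gamma_tx)(u,u')\]
weakly, because the differences are bounded and mutually orthogonal. Hence $\Gamma_t\cC\subset\cC$, and $L^2(\cC)$ is a graded subspace. It is invariant under $z=\ell+\ell^*$, and so under $\ell^*$.

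Now let $\|y\|\le1$. Since $\|\xi e_N\|_2^2=\lambda\|\xi\|_2^2$ on $L^2(M^\omega)$, and $h$ commutes with $e_N$,
\[\lambda\|\ell^*(yh)\|_2^2=\|\ell^*ye_N(he_N)\|_2^2\le\|E_B(ye_Ny^*)\|\,\lambda\|h\|_2^2.\]
With $y'=(1-y^*y)^{1/2}$ we have $E_B(ye_Ny^*)+E_B(y'e_Ny')=E_B(e_N)=\lambda$, and the lemma follows.
\end{proof}

For a probability vector $\beta$, put $H_\beta=\{h\in(e\cH)^k:\sum\sqrt{\beta_i}\,h_i=0\}$.

\begin{lemma}\label{generic}
Let $q\in M_\cP$ be a non-zero projection, and suppose $\vartheta:=\lambda/(\tau(q)\min\beta_i)\le1$. There is a partition $\pi_1,\dots,\pi_k$ of $q$ in $M^\omega$, with $\tau(\pi_i)=\beta_i\tau(q)$ and $E'(\pi_i)\le\beta_i$, such that the following hold for all contractions $y\in M_\cP$ and all $h\in H_\beta$.
\begin{enumerate}
\item $E(y^*\pi_iy)=\beta_iE(y^*qy)+O(\sqrt\vartheta\,\beta_i)$.
\item If $\xi=\sum\beta_i^{-1/2}\pi_iyh_i$ and $s\le q$ is a projection in $M_\cP$, then
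\[\|s\xi\|_2\ge(\tau(s)/\tau(q))^{1/2}\|\xi\|_2-2\sqrt\vartheta\,\|h\|_2.\]
\item If $\|E(1-q)\|\le\eta\le1$, then
\[\Big\|\sum\beta_i^{-1/2}[qh_iq,\pi_i]\Big\|_2\ge\big(\sqrt2-O(\sqrt\eta+\sqrt\vartheta)\big)\|h\|_2.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V=q\ell q/\sqrt{\tau(q)}$ and $P=VV^*$. Then $V^*V=q$, and $V+V^*$ is a semicircular element of $qM^\omega q$. Let the $\pi_i$ be its spectral projections for a partition of $[-2,2]$ into sets of semicircular measure $\beta_i$. The range of $q-P$ is wandering for $V$, so
\begin{equation}\label{wander}
(q-P)\pi_i(q-P)=\beta_i(q-P).
\end{equation}
That range contains $qL^2(\cP)$, so $E_\cP(\pi_i)=\beta_iq$. This gives the claims on $\tau(\pi_i)$ and $E'(\pi_i)$.

We test the rest on $\cH'$. For $g\in e\cH'$, Lemma \ref{letter} gives $\|Pyg\|_2\le\sqrt{\vartheta\beta_i}\,\|g\|_2$ for every $i$. By Eq. \eqref{wander}, $\|\pi_iyg\|_2$ differs from $\sqrt{\beta_i}\,\|qyg\|_2$ by at most $2\sqrt{\vartheta\beta_i}\,\|g\|_2$. This proves item 1, since left multiplication by elements of $N^\omega$ is faithful on the range of $e$, by Eq. \eqref{trvalues}.

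For item 2, split $yh_i=Pyh_i+(1-P)yh_i$. The first terms contribute to $\xi$ a vector of norm at most $\sqrt\vartheta\,\|h\|_2$. The contribution of the second terms is killed by $1-P$, by Eq. \eqref{wander} and the definition of $H_\beta$. Thus
\begin{equation}\label{inP}
\|(1-P)\xi\|_2\le\sqrt\vartheta\,\|h\|_2.
\end{equation}
Since $PsP=(\tau(s)/\tau(q))P$, item 2 follows.

For item 3, take $y=1$ and put $\xi'=\sum\beta_i^{-1/2}h_i\pi_i$. The vector to be estimated is $q\xi'-\xi q$. By item 1, both $\|\xi\|_2^2$ and $\|\xi'\|_2^2$ equal $(1+O(\eta+\sqrt\vartheta))\|h\|_2^2$. As $P$ commutes with right multiplications, $\|P\xi'\|_2\le\sqrt\vartheta\,\|h\|_2$. Together with Eq. \eqref{inP}, this gives $\langle\xi,\xi'\rangle=O(\sqrt\vartheta)\|h\|_2^2$. Finally,
\[\|\pi_ih_i(1-q)\|_2\le\sqrt{\beta_i}\,\|h_i(1-q)\|_2+\|Ph_i\|_2\le\sqrt{\beta_i}\,(\sqrt\eta+\sqrt\vartheta)\|h_i\|_2.\]
So $\|\xi(1-q)\|_2\le(\sqrt\eta+\sqrt\vartheta)\|h\|_2$. Taking adjoints gives the same bound for $(1-q)\xi'$.
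\end{proof}

\section{Exact solutions of small rank}\label{sec:rank}

In this section constants may depend on the inclusion and on the problem considered.

Call an algebra $\cA$ \emph{admissible} if it is a finite direct sum of corners of matrix algebras over $M$ or over $N$. It carries the trace $\tr$ given by summing $\tau$ over the diagonal entries. Let $\cH_\cA\subset L^2(\cA^\omega)$ consist of the elements with entries in $\cH$. For a projection $p\in\cA$, Eq. \eqref{trvalues} shows that $\dim p\cH_\cA p$ is at least a positive constant times $\tr(p)^2$, and $\dim\cH_\cA p$ is at most a constant times $\tr(p)$.

Call a linear map between admissible algebras \emph{elementary} if it preserves adjoints and is given by a matrix over the algebra generated by $e$ and the $L_y,R_y$ with $y\in M$.

\begin{definition}
A \emph{convex problem} on an admissible algebra $\cA$ is a system
\begin{equation}\label{convex}
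x\ge0,\qquad\Phi(x)=y,\qquad\Psi(x)\ge0.
\end{equation}
Here $\Phi$ is elementary with norm closed range, and $\Psi$ is the sum of a hermitian constant and an elementary map $\Psi_0$. We require that the solution set $\cF\subset\cA$ be norm bounded, and that it contain a point $x^0$ with $x^0$ and $\Psi(x^0)$ invertible.

A solution $x\in\cA^\omega$ of Eq. \eqref{convex} with support $p$ is \emph{regular} if $\Psi(x)$ is invertible and $\Phi(\cH_\cA p+p\cH_\cA)$ is dense in $\Phi(\cH_\cA)$.
\end{definition}

\begin{proposition}\label{rank}
Let $x\in\cA^\omega$ be a regular solution of a convex problem, and let $\varepsilon>0$. Then there is $\bar x\in\cF$ such that $\tr(\supp\bar x_j)\le\tr(\supp x_j)+\varepsilon$ in each direct summand $j$ of $\cA$.
\end{proposition}

We need a lifting lemma first. It uses a quasi-central cut-off, a device familiar from \cite{KR}.

\begin{lemma}\label{lift}
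Every solution $x\in\cA^\omega$ of a convex problem is represented by a sequence in $\cF$.
\end{lemma}
\begin{proof}
Represent $x$ by a bounded sequence $x_n\ge0$. All limits are along $\omega$. The entries of $\Phi(x_n)-y$ and of the negative part of $\Psi(x_n)$ tend to zero in $\|\cdot\|_2$; call them the errors. Let $F_n\subset M$ consist of the entries of $x_n$, $x^0$, $y$ and the units of the algebras, the coefficients of $\Phi$ and $\Psi$, and all their adjoints.

A projection $p\in M$ lies under $\supp E(p)\in N$. This has trace at most $d\tau(p)$, since the support of $e_Npe_N$ is subequivalent to $p$. So there is a projection $p_0\in N$, depending on $n$, with $\tau(p_0)\to0$ and $\|(1-p_0)u\|\to0$ for every error $u$. For the same reason there are projections $p_0\le p_1\le\cdots$ in $N$ with $ap_j=p_{j+1}ap_j$ for all $a\in F_n$, and with $\tau(p_j)\le K^j\tau(p_0)$ for a constant $K$. Put $\chi=1-J^{-1}\sum_{j<J}p_j$. Each $a\in F_n$ is block tridiagonal for this chain, so $\|[\chi,a]\|\le2\|a\|/J$. Let $J\to\infty$ so slowly that $\tau(\chi)\to1$.

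Let $\tilde x_n$ be the compression to $\cA$ of
\[\chi^{1/2}x_n\chi^{1/2}+(1-\chi)^{1/2}x^0(1-\chi)^{1/2},\]
with $\chi$ acting diagonally. This sequence represents $x$. Since $E$ is $N$-bimodular and $\chi p_0=0$, we have $\|\Phi(\tilde x_n)-y\|\to0$ and $\Psi(\tilde x_n)\ge-o(1)$. As $\Phi$ has closed range, there are hermitian $v_n$ with $\|v_n\|\to0$ and $\Phi(\tilde x_n+v_n)=y$. For suitable $t_n\to0$, the elements $(1-t_n)(\tilde x_n+v_n)+t_nx^0$ lie in $\cF$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank}]
Fix a small $b>0$, and represent $x$ by a sequence $x^{(n)}\in\cF$. We proceed in three steps.

\medskip\noindent\textbf{Step 1: a minimizer.}
Let $m$ be the dimension of the closure of $\Phi(\cH_\cA)$. Define $D_x(H,H')=\Phi(Hx+xH')$ on $\cH_\cA\oplus\cH_\cA$. By regularity, there is $\gamma>0$ such that the spectral projection $1_{(\gamma,\infty)}(|D_x^*|)$ has trace greater than $m-b$. Consider the following conditions on $x'\in\cF$, where $c>0$ is fixed with $\Psi(x)\ge2c$:
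\begin{enumerate}
\item[(a)] $1_{(\gamma,\infty)}(|D_{x'}^*|)$ has trace greater than $m-b$;
\item[(b)] $\tr 1_{[0,c]}(\Psi(x'))<b$;
\item[(c)] $\tr(\supp x'_j)>\tr(\supp x_j)-b$ for all $j$.
\end{enumerate}
Any sequence in $\cF$ representing $x$ satisfies them for $\omega$-almost all $n$. Indeed, the relevant spectral distributions converge; for (a) this follows from Eq. \eqref{trformula}. Hence there is $\varrho>0$ such that, for $\omega$-almost all $n$, they hold whenever $\|x'-x^{(n)}\|_2\le\varrho$.

Choose $K$ with $K\varrho^2\ge\tr(1)+b$, and $L$ with $\exp(-L)=b$. Let $F(s)=1-\exp(-s/\delta)$, where $\delta>0$ will be specified in Step 3, independently of $n$. Fix an $n$ as above for which also $\tr F(x^{(n)})\le\tr(\supp x)+b$.

The Borwein-Preiss principle \cite[Theorem 2.5.2]{BZ} says that, given a bounded continuous function on a bounded complete metric space and summable weights $\mu_i>0$, there are points $y_i$ such that the function plus $\sum\mu_i\operatorname{dist}(\cdot,y_i)^2$ attains its minimum. The set $\cF$ is complete for $\|\cdot\|_2$. So there is $\bar x\in\cF$ minimizing
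\[\mathcal J(x')=\tr F(x')+K\|x'-x^{(n)}\|_2^2+\sum_i\mu_i\|x'-y_i\|_2^2,\]
where $\sum\mu_i\le1$ is so small that the last sum is at most $b$ on $\cF$. Comparison with $x^{(n)}$ shows that $\bar x$ satisfies (a)--(c), and that
\begin{equation}\label{Fbound}
\tr F(\bar x)\le\tr(\supp x)+2b.
\end{equation}
By Lemma \ref{lift}, $\bar x$ also minimizes $\mathcal J$ among all solutions in $\cA^\omega$.

\medskip\noindent\textbf{Step 2: a direction.}
We claim that $\tr1_{(0,L\delta]}(\bar x)\le K_0\sqrt b$, where $K_0$ depends only on the problem. Suppose not. Then $f=1_{[\delta_0,L\delta]}(\bar x)$ has $\tr(f)>K_0\sqrt b$ for some $\delta_0>0$.

Consider those $Y\in f\cH_\cA f$ for which $\Phi(Y)$ lies in the range of the projection in (a). This condition has codimension at most $b$. For such $Y$, inverting $D_{\bar x}$ on that range gives $H,H'$ such that
\[X=Y+H\bar x+\bar xH'\]
satisfies $\Phi(X)=0$. The map $Y\mapsto(H,H')$ is a matrix over $\bar\cS$, of norm at most $\|\Phi\|/\gamma$. Impose also $\Psi_0(X)g=g\Psi_0(X)=0$, where $g=1_{[0,c]}(\Psi(\bar x))$. By (b), this has codimension at most a constant times $b$. If $K_0$ is large enough, the remaining $Y$ form the range of a projection $\Pi$ of trace at least $b$.

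Apply $\Pi$ to the vectors that have $z$ in one coordinate and zero in the others. The squares of the norms of the results sum to the trace of $\Pi$. Choose the largest, and apply Lemma \ref{khin} to each entry. We obtain $Y,H,H'\in\cA^\omega$ satisfying all these conditions, with
\[\|Y\|,\|H\|,\|H'\|\le K_1,\qquad\|Y\|_2\ge1/K_1.\]
Here and below, $K_1,K_2,\dots$ are independent of $\delta$, $\delta_0$ and $n$. Passing to the real or the imaginary part and enlarging $K_1$, we may assume that $Y=Y^*$ and $H'=H^*$.

\medskip\noindent\textbf{Step 3: the second variation.}
For small real $t$ we have $\bar x+tY\ge0$. The positive operator $(1+tH)(\bar x+tY)(1+tH)^*$ differs from $\bar x+tX$ by at most $K_2t^2$ in norm. Also $\Phi(\bar x+tX)=y$, and $\Psi(\bar x+tX)\ge0$ for small $t$. So, for a suitable $K_3$ and all small $t$,
\[x(t)=(1-K_3t^2)(\bar x+tX)+K_3t^2x^0\]
is a solution in $\cA^\omega$.

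The second derivative of $\tr F(\bar x+tX)$ at $t=0$ equals
\[-\delta^{-2}\int_0^1\tr\big(X\exp(-u\bar x/\delta)X\exp(-(1-u)\bar x/\delta)\big)\,du\le-\delta^{-2}b\,\|fXf\|_2^2.\]
Since $\|fXf-Y\|\le2K_1L\delta$, we have $\|fXf\|_2\ge1/(2K_1)$ when $\delta$ is small. Therefore
\[\limsup_{t\to0}\frac{\mathcal J(x(t))+\mathcal J(x(-t))-2\mathcal J(\bar x)}{t^2}\le-\frac{b}{4K_1^2\delta^2}+\frac{K_4}{\delta}+K_4.\]
We choose $\delta$ so small that the right side is negative. This contradicts minimality, and proves the claim.

Finally, $F\ge1-b$ on $(L\delta,\infty)$. The claim and Eq. \eqref{Fbound} give
\[\tr(\supp\bar x)\le K_0\sqrt b+\frac{\tr(\supp x)+2b}{1-b}.\]
Together with (c), this gives the required bound in each summand when $b$ is small.
\end{proof}

\section{Multivariable carpenter theorems in extremal subfactors}\label{sec:main}

In this section $\alpha$ is a probability vector with positive entries, and $\theta=\lambda/\min\alpha_i$.

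\subsection{Passing to a smaller corner}\label{sec:corner}

As in \cite{MR}, we need a class of problems that is preserved by the inductive step.

\begin{definition}
An \emph{$\eta$-datum} in $N\subset M$ consists of a projection $r\in M$ and hermitian operators $b_1,\dots,b_k\in N$ such that $\sum b_i=E(r)$ and $\|b_i-\alpha_i\|\le\eta\alpha_i$. In particular, $\|E(1-r)\|\le\eta$.
\end{definition}

\begin{lemma}\label{Ind}
There are absolute constants $\eta>0$ and $C$ such that the following holds when $\theta\le1/C$. Let $f\in N$ be a projection of trace $2/3$, let $g=1-f$, and let $(r,b)$ be an $\eta$-datum in $fNf\subset fMf$. Then there are mutually orthogonal projections $p_1,\dots,p_k\in M$ such that
\begin{enumerate}
\item $\sum p_i=r+s'$ for a projection $s'\le g$;
\item $E(p_i)=b_i+c_i$, where $c_i\in gNg$ and $\|c_i\|\le\eta\alpha_i/2$.
\end{enumerate}
\end{lemma}

In block form with respect to $f$ and $g$, the lemma says that
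\[p_i=\begin{pmatrix}\rho_i&\ast\\ \ast&\ast\end{pmatrix},\qquad
\sum_ip_i=\begin{pmatrix}r&0\\0&s'\end{pmatrix},\qquad
E(p_i)=\begin{pmatrix}b_i&0\\0&c_i\end{pmatrix}.\]
We construct the $\rho_i$ in section \ref{sec:diag} and the other blocks in section \ref{sec:off}.

\begin{proof}[Proof of Theorem \ref{main}](Assuming Lemma \ref{Ind}.)
Cut $N$ by finitely many joint spectral projections of the $A_i$, and discard the $A_i$ that vanish on a given piece. We may thus assume that $\|A_i-\alpha_i\|\le\eta\alpha_i/2$ for a probability vector $\alpha$ with entries at least $C/d$. In a masa of $N$ containing the $A_i$, choose orthogonal projections $f_1,f_2,\dots$ with $\tau(f_n)=2^{-n}$.

Start with the datum $r_1=f_1$, $b_{i,1}=A_if_1$. Given an $\eta$-datum $(r_n,b_{i,n})$ in the corner $f_n$, apply Lemma \ref{Ind} in the corner $f_n+f_{n+1}$. We get projections $p_{i,n}$ with
\[\sum_ip_{i,n}=r_n+s_{n+1},\qquad E(p_{i,n})=b_{i,n}+c_{i,n+1}.\]
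Then $r_{n+1}=f_{n+1}-s_{n+1}$ and $b_{i,n+1}=A_if_{n+1}-c_{i,n+1}$ form an $\eta$-datum in the corner $f_{n+1}$.

The projections $r_n+s_{n+1}$ are mutually orthogonal and sum to $1$. So the strong sums $p_i=\sum_np_{i,n}$ form a partition of the identity, and $E(p_i)=\sum_nA_if_n=A_i$.
\end{proof}

\subsection{The diagonal block}\label{sec:diag}

We first solve the problem in the ultrapower.

\begin{lemma}\label{ultra}
There is an absolute constant $\eta_1>0$ with the following property. Let $\theta\le\eta_1$, and let $(q,b)$ be an $\eta_1$-datum in $N^\omega\subset M^\omega$. Then there is a partition $p_1,\dots,p_k$ of $q$ in $M^\omega$ with $E(p_i)=b_i$, such that $S\mapsto(E[S,p_i])_i$ maps $q\cH q$ onto $\{n\in(e\cH)^k:\sum n_i=0\}$.
\end{lemma}
\begin{proof}
Fix a small absolute constant $\zeta$, then an even integer $J\ge\zeta^{-2}$, and then $\eta_1$ very small in terms of $\zeta$ and $J$. The constants in $O(\cdot)$ do not depend on these choices. Put $\beta_i=\tau(b_i)/\tau(q)=(1+O(\eta_1))\alpha_i$, and take $\pi_i$ from Lemma \ref{generic}. Here $\vartheta=O(\eta_1)$.

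We look for $p_i=x\pi_ix^*$, with $x\in qM^\omega q$ in the region
\begin{equation}\label{near}
\|x-q\|\le\zeta,\qquad\tn{(x-q)\pi_i}\le\zeta\sqrt{\beta_i}\quad(1\le i\le k).
\end{equation}
In this region $\tn{x\pi_i}=O(\sqrt{\beta_i})$.

\medskip\noindent\textbf{Step 1: the linearization.}
For $x$ as in Eq. \eqref{near}, define $D_xh=\sum\beta_i^{-1/2}[x^*h_ix,\pi_i]$ on $(e\cH)^k$. Its adjoint is
\[D_x^*S=\big(\beta_i^{-1/2}E(x[S,\pi_i]x^*)\big)_i.\]
Since the $\pi_i$ are orthogonal, Eq. \eqref{near} gives $\|D_x-D_q\|=O(\zeta)$. By Lemma \ref{generic}, $\|D_xh\|_2\ge\|h\|_2$ on $H_\beta$. Also $D_x=0$ on $H_\beta^\perp$. So $D_x^*$ has range $H_\beta$, and the range projection $\Pi_x$ of $D_x$ satisfies
\[\Pi_x\le D_xD_x^*\le2\sum_l\beta_l^{-1}(R_{\pi_l}GR_{\pi_l}+L_{\pi_l}GL_{\pi_l}),\qquad G=L_{x^*}R_x\,e\,L_xR_{x^*}.\]
For $a\ge0$, Eq. \eqref{trvalues} gives $\Tr(L_aR_{\pi_i}G)\le\lambda\tau(xax^*)\tn{x\pi_i}^2=O(\lambda\beta_i)\tau(a)$. Hence
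\[\Tr(L_aR_{\pi_i}\Pi_x)\le2\beta_i^{-1}\Tr(L_aR_{\pi_i}G)+2\sum_l\beta_l^{-1}\Tr(L_{\pi_la\pi_l}R_{\pi_i}G)=O(\vartheta\beta_i)\tau(a).\]
The range of $\Pi_x$ lies in $q\cH q$ and is closed under adjoints. We conclude that
\begin{equation}\label{marg}
\fl(R_{\pi_i}\Pi_x)=O(\sqrt{\vartheta\beta_i}),\qquad\fl(\Pi_x)=\fr(\Pi_x)=O(\sqrt\vartheta).
\end{equation}

\medskip\noindent\textbf{Step 2: halving the error.}
Say that $x$ has \emph{error at most $\varepsilon$} if $\tau(x\pi_ix^*)=\tau(b_i)$ for all $i$, and
\[a=q-xx^*,\qquad a_i=\beta_i^{-1}\big(b_i-E(x\pi_ix^*)\big)\]
have norm at most $\varepsilon$. The point $x=q$ has error at most $\varepsilon_0=O(\sqrt{\eta_1})$. Suppose that $x$ has error at most $\varepsilon\le\varepsilon_0$. We assume for now that $x$ and the points constructed from it satisfy Eq. \eqref{near}.

We have $\tau(a)=\tau(a_i)=0$ and $\sum\beta_ia_i=E(a)$. The polar decomposition gives $xx^*-x^*x=O(\zeta\varepsilon)$, so $\tau(a\pi_i)=O(\zeta\varepsilon\beta_i)$. Put
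\[C_l=4\varepsilon q+a+q(a_l-E(a))q\ge0.\]
Since $E(\pi_i)=\beta_i+O(\zeta\beta_i)$, and $\|E(qnq)-n\|\le3\eta_1\|n\|$ for $n\in N^\omega$, we have
\begin{equation}\label{Cl}
\begin{gathered}
\sum_l\beta_lC_l=4\varepsilon q+a,\qquad E(C_i)=4\varepsilon+a_i+O(\zeta\varepsilon),\\
\tau(C_l\pi_i)=\big(4\varepsilon+O(\zeta\varepsilon)\big)\beta_i.
\end{gathered}
\end{equation}

Let $\cP$ be a base containing all of this, and set $x_0=x$. For $j=1,\dots,J$, take $z_j$ fresh over a base containing $\cP$ and everything constructed so far. With $\mathrm i=\sqrt{-1}$, put
\[Y_j=\mathrm i^{\,j}\sum_lC_l^{1/2}z_j\pi_l,\qquad S_j^0=Y_j+Y_j^*,\qquad S_j=(1-\Pi_{x_{j-1}})S_j^0,\]
\[x_j=x_{j-1}\big(q+\mathrm iJ^{-1/2}S_j\big).\]
The element $S_j$ is hermitian and $D_{x_{j-1}}^*S_j=0$. So the first order terms cancel, and with $v_j=x_{j-1}S_j$,
\begin{equation}\label{exact}
x_Jx_J^*=xx^*+\frac1J\sum_jv_jv_j^*,\qquad E(x_J\pi_ix_J^*)=E(x\pi_ix^*)+\frac1J\sum_jE(v_j\pi_iv_j^*).
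\end{equation}
We have $S_j^0=T_jz_j$, where $T_j$ has coefficients in $M_\cP$ and $\|T_j\|=O(\sqrt\varepsilon)$. Moreover $v_j-S_j^0=(x_{j-1}-q)S_j-\Pi_{x_{j-1}}S_j^0$. Lemma \ref{khin} and Eq. \eqref{marg} give
\begin{equation}\label{sizes}
\begin{aligned}
\|v_j\|&=O(\sqrt\varepsilon),&\qquad\|v_j-S_j^0\|&=O(\zeta\sqrt\varepsilon),\\
\tn{v_j\pi_i}&=O(\sqrt{\varepsilon\beta_i}),&\tn{(v_j-S_j^0)\pi_i}&=O(\zeta\sqrt{\varepsilon\beta_i}).
\end{aligned}
\end{equation}
Thus we may replace $v_j$ by $S_j^0$ in Eq. \eqref{exact}, at a cost of $O(\zeta\varepsilon)$ and $O(\zeta\varepsilon\beta_i)$ respectively. By the last part of Lemma \ref{khin}, applied to $T_j$ and to $R_{\pi_i}T_j$, we may then replace $(S_j^0)^2$ and $S_j^0\pi_iS_j^0$ by their expectations onto $\cP$, at the same cost.

For $y\in M_\cP$ the expectations of $Y_jyY_j$ cancel in pairs, because of the factors $\mathrm i^{\,j}$. So
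\[\frac1J\sum_jE_\cP(S_j^0yS_j^0)=\sum_l\big(\tau(\pi_ly)C_l+\tau(C_ly)\pi_l\big).\]
Taking $y=q$ and $y=\pi_i$, and using Eq. \eqref{Cl}, we obtain
\[x_Jx_J^*=(1+8\varepsilon)q+O(\zeta\varepsilon),\qquad E(x_J\pi_ix_J^*)=(1+8\varepsilon)b_i+O(\zeta\varepsilon\beta_i).\]
Let $x'=x_J\sum t_i\pi_i$, where $t_i>0$ and
\[t_i^2=\tau(b_i)/\tau(x_J\pi_ix_J^*)=(1+8\varepsilon)^{-1}+O(\zeta\varepsilon).\]
Then $x'$ has error $O(\zeta\varepsilon)$, which is at most $\varepsilon/2$ by the choice of $\zeta$.

\medskip\noindent\textbf{Step 3: the limit.}
Iterate Step 2, starting from $q$. By Eq. \eqref{sizes}, the sum of all increments is $O(\sqrt{J\varepsilon_0})$ in operator norm, and $O(\sqrt{J\varepsilon_0\beta_i})$ in the seminorm $\tn{\,\cdot\,\pi_i}$. For small $\eta_1$, induction shows that Eq. \eqref{near} holds throughout. The iterates converge in norm to a unitary $x$ of $qM^\omega q$ that satisfies Eq. \eqref{near} and $E(x\pi_ix^*)=b_i$. The last assertion of the lemma says that $D_x^*$ has range $H_\beta$, which was shown in Step 1.
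\end{proof}

Proposition \ref{rank} will turn these projections into positive operators in $M$ of slightly larger rank. In section \ref{sec:off} we will need the resulting operators to be uniformly far from a partition into projections, in the sense of item 2 below.

\begin{proposition}\label{povm}
There is an absolute constant $\eta>0$ with the following property. Let $0<\kappa\le\eta$, let $\theta$ be small enough in terms of $\kappa$ alone, and let $(r,b)$ be an $\eta$-datum in $N\subset M$. Then there are positive $\rho_i\in M$ with $\sum\rho_i=r$ and $E(\rho_i)=b_i$, such that
\begin{enumerate}
\item $\tau(\supp\rho_i)\le\tau(b_i)+3\kappa\alpha_i$;
\item for all $n_1,\dots,n_k\in N$ with $\sum\alpha_in_i=0$,
\[\sum_i\tau(n_i^*b_in_i)-\Big\|\sum_i\rho_in_i\Big\|_2^2\ge\frac\kappa{10}\sum_i\alpha_i\|n_i\|_2^2.\]
\end{enumerate}
\end{proposition}
\begin{proof}
We set up a convex problem on $\cA=(rMr)^k$, with
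\[\Phi(\rho)=\Big(\sum\rho_i,E(\rho_1),\dots,E(\rho_k)\Big)=(r,b_1,\dots,b_k).\]
Let $\Omega\in M_k(\mathbb C)$ be the projection onto the complement of $(\sqrt{\alpha_i})_i$, and put
\[\Theta(\rho)=\big[\alpha_i^{-1/2}E(m_\mu^*\rho_i)\big]_{\mu,i}\,\Omega,\qquad\Delta=\Omega\operatorname{diag}\Big(\frac{b_i}{\alpha_i}-\frac\kappa{10}\Big)\Omega+1-\Omega.\]
Item 2 says that $\Theta(\rho)^*\Theta(\rho)\le\Delta$, that is,
\[\Psi(\rho):=\begin{pmatrix}1&\Theta(\rho)\\ \Theta(\rho^*)^*&\Delta\end{pmatrix}\ge0.\]

The map $\phi(n)=E(rnr)$ on $N$ is within $3\eta$ of the identity, so it is invertible. Any $(y,n_1,\dots,n_k)\in rMr\oplus N^k$ with $E(y)=\sum n_i$ is the image under $\Phi$ of $(\alpha_iy+r\phi^{-1}(n_i-\alpha_iE(y))r)_i$. So $\Phi$ has closed range. The operators $\rho_i^0=r\phi^{-1}(b_i)r=\alpha_ir+O(\eta\alpha_i)$ solve the equations and are invertible in $rMr$. If $\sum\alpha_in_i=0$, then
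\[\Big\|\sum\rho_i^0n_i\Big\|_2=O(\eta)\Big(\sum\alpha_i\|n_i\|_2^2\Big)^{1/2}.\]
So $\Psi(\rho^0)$ is positive and invertible for small $\eta$. We also take $\eta\le\eta_1/4$.

We now construct a regular solution. Lemma \ref{generic}, with weights $(\kappa,1-\kappa)$, gives a projection $r_0\le r$ in $M^\omega$ with $\tau(r_0)=\kappa\tau(r)$ and $3\kappa/4\le E(r_0)\le2\kappa$. Choose $s_0\le r-r_0$ of the same trace. Apply Lemma \ref{generic} again, over a larger base, to $r_0+s_0$ and the weights $\alpha$. Here $\vartheta\le\theta/\kappa$. Call the resulting partition $\pi_i$, and put $\rho_i'=r_0\pi_ir_0$. For small $\theta$,
\[\sum\rho_i'=r_0,\qquad\tau(\supp\rho_i')\le2\kappa\alpha_i,\qquad\kappa\alpha_i/2\le E(\rho_i')\le3\kappa\alpha_i.\]
So $q=r-r_0$ and $b_i-E(\rho_i')$ form an $\eta_1$-datum. Let $p_i$ be the partition given by Lemma \ref{ultra}, and put $\rho_i=\rho_i'+p_i$. This solves the equations, and $\tau(\supp\rho_i)\le\tau(b_i)+2\kappa\alpha_i$.

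For this $\rho$, the left side of item 2 equals $\|s_0\sum\pi_ir_0n_i\|_2^2$. By item 2 of Lemma \ref{generic}, it is at least
\[\big(\sqrt\kappa/2-2\sqrt\vartheta\big)^2\sum\alpha_i\|n_i\|_2^2\ge\frac\kappa9\sum\alpha_i\|n_i\|_2^2\]
whenever $n_i\in e\cH$ and $\sum\alpha_in_i=0$. Hence $\Psi(\rho)$ is positive and invertible.

It remains to check the density condition. Let $(y,n)\in\Phi(\cH_\cA)$. Subtracting $\Phi((y\rho_i)_i)$, we may assume that $y=0$, and then $\sum n_i=0$. By Lemma \ref{ultra}, $n_i=E[S,p_i]$ for some $S\in q\cH q$. Since $[S,p_i]=[S,\rho_i]$ and these commutators sum to zero, $(0,n)=\Phi(([S,\rho_i])_i)$. So $\rho$ is regular, and Proposition \ref{rank} completes the proof.
\end{proof}

\subsection{The off-diagonal block}\label{sec:off}

\begin{proposition}\label{isom}
There are absolute constants $\varepsilon_1>0$ and $C_1$ with the following property. Let $g\in N$ and $s\in M$ be projections with $\tau(g)=1/3$ and $\tau(s)\le\varepsilon_1$. Let $y_1,\dots,y_k\in sM$ be such that $\sum y_je_Ny_j^*$ dominates its own support projection $Q$, and
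\[\lambda\sum y_jy_j^*\le\varepsilon_1,\qquad\lambda\sum y_j^*y_j\le\varepsilon_1.\]
Let $t_1,\dots,t_k\in sMs$ be positive contractions. Then there is $W\in gMs$ such that, for all $i$ and $j$,
\[W^*W=s,\qquad E(Wy_j)=0,\qquad\|E(Wt_iW^*)\|\le C_1(\lambda+\tau(t_i)).\]
\end{proposition}
\begin{proof}
We may assume $s\ne0$.

\medskip\noindent\textbf{Step 1: a solution in $M^\omega$.}
Choose $g'\le g$ in $N$ with $\tau(g')=1/6$. Let $Q'\in\cS$ be the projection $\xi\mapsto(Q\xi^*)^*$, where $M_1$ acts on $L^2(M^\omega)$ as usual. Its kernel is defined by the equations $E(\xi y_j)=0$. It commutes with $L_{g'}$ and $R_s$, and $Q'\le\sum R_{y_j^*}eR_{y_j}$. By Eq. \eqref{trvalues}, $\fl(Q')$ and $\fr(Q')$ are at most $\sqrt{\varepsilon_1}$.

Let $z=\ell+\ell^*$ be fresh, and put $W_0=\sqrt6\,g'zs$. Since $\ell^*g'\ell=1/6$ and $\|s\ell\|^2=\tau(s)$,
\begin{equation}\label{W0}
W_0^*W_0=s+O(\sqrt{\varepsilon_1}).
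\end{equation}
The operator $G=\ell^*g'$ on $\cH'$ intertwines right multiplications, and $\|Ge\|^2\le\lambda$ by Lemma \ref{letter}. So $GQ'G^*\le\sum R_{y_j^*}GeG^*R_{y_j}\le\varepsilon_1$, and
\begin{equation}\label{angle}
\|L_{W_0^*}Q'\|=O(\sqrt{\varepsilon_1}).
\end{equation}

We start from $W_1=(1-Q')W_0$. By Lemma \ref{khin}, $W_1=W_0+O(\sqrt{\varepsilon_1})$. Suppose that $W\in g'M^\omega s$ satisfies $Q'W=0$ and $\|W^*W-s\|\le\varepsilon\le1/2$, and that $\|W-W_0\|\le1/8$. Let $w\le g'$ be the range projection of $W$. By Eq. \eqref{angle}, $\|L_wQ'\|\le2\|L_{W^*}Q'\|\le1/2$. So
\[\Pi:=L_w\vee Q'\le2(L_w+Q').\]
The projection $\Pi$ commutes with $L_{g'}$ and $R_s$. Since $\tau(w)=\tau(s)$, both $\fl(\Pi R_s)$ and $\fr(\Pi R_s)$ are $O(\sqrt{\varepsilon_1})$.

Put $a=(1+2\varepsilon)s-W^*W\ge0$. With a new fresh element $z_1$, let
\[v_0=\sqrt6\,g'z_1a^{1/2},\qquad v=(1-\Pi)v_0.\]
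Then $v\in g'M^\omega s$, $Q'v=0$ and $W^*v=0$. Lemma \ref{khin} gives $v-v_0=O(\sqrt{\varepsilon_1\varepsilon})$. As in Eq. \eqref{W0}, it follows that $v^*v=a+O(\sqrt{\varepsilon_1}\,\varepsilon)$. So $W'=(1+2\varepsilon)^{-1/2}(W+v)$ satisfies $\|W'^*W'-s\|\le\varepsilon/2$ and $W'-W=O(\sqrt\varepsilon)$.

The first value of $\varepsilon$ is $O(\sqrt{\varepsilon_1})$, so the iterates stay within $O(\varepsilon_1^{1/4})\le1/8$ of $W_0$. They converge in norm to some $W\in g'M^\omega s$ with $W^*W=s$, $Q'W=0$ and $\|L_wQ'\|\le1/2$. By Lemma \ref{khin},
\[\tn{W_1t_i^{1/2}}=O\big(\sqrt{\lambda+\tau(t_i)}\big),\qquad\tn{vt_i^{1/2}}=O\big(\sqrt{\varepsilon(\lambda+\tau(t_i))}\big).\]
Summing, we get $\|E(Wt_iW^*)\|\le\frac12C_1(\lambda+\tau(t_i))$ for an absolute constant $C_1\ge3$.

\medskip\noindent\textbf{Step 2: a solution in $M$.}
The basis identifies $M_1$ with a corner of a matrix algebra over $N$. Let $q=s-Q$, and consider on $\cA=qM_1q$ the problem
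\[\sigma\ge0,\qquad E_M(\sigma)=\lambda s,\qquad t_i^{1/2}\sigma t_i^{1/2}\le C_1(\lambda+\tau(t_i))\quad(1\le i\le k).\]
The maps involved are elementary, and the solutions are bounded by the Pimsner-Popa inequality. Since $E_M(Q)\le\varepsilon_1$, the map $a\mapsto E_M(qaq)$ on $sMs$ is within $3\varepsilon_1$ of the identity. So $E_M(\cA)=sMs$, and there is a solution $\sigma^0=\lambda qaq$ with $s/2\le a\le2s$. Thus we have a convex problem.

The element $\sigma=W^*e_NW$ is a solution in $\cA^\omega$, and $\tau(\supp\sigma)\le\lambda/6$. It satisfies the upper bounds strictly, because $\|t_i^{1/2}\sigma t_i^{1/2}\|=\|E(Wt_iW^*)\|$. For $v\in g'\cH s$ with $Q'v=0$, the vector $W^*e_Nv$ lies in $(\supp\sigma)\cH_\cA$, and its image under $E_M$ is $\lambda W^*v$. If $h\in s\cH s$ is orthogonal to all these images, then $Wh$ lies in the ranges of both $Q'$ and $L_w$, so $h=0$. Hence $\sigma$ is regular.

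Proposition \ref{rank} gives a solution $\bar\sigma\in M_1$ with $\tau(\supp\bar\sigma)\le\lambda/3=\tau(ge_N)$. Choose a partial isometry $u\in M_1$ with $u^*u=\supp\bar\sigma$ and $uu^*\le ge_N$. Then $u\bar\sigma^{1/2}=e_N\bar W$ for some $\bar W\in gMs$, and $\bar W^*e_N\bar W=\bar\sigma$. The equation $E_M(\bar\sigma)=\lambda s$ gives $\bar W^*\bar W=s$. The equation $\bar\sigma Q=0$ gives $E(\bar Wy_j)=0$. The upper bounds on $\bar\sigma$ give the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Ind}]
Take $\eta$ from Proposition \ref{povm}. Fix $\kappa\le\eta$ with $3\kappa\le\varepsilon_1$ and $4C_1\kappa\le\eta/2$. Choose $C$ so large that, when $\theta\le1/C$, Proposition \ref{povm} applies and $\theta\le\min\{\kappa,\varepsilon_1\kappa/10\}$. Let $\rho_i\in fMf$ be the operators it provides.

We dilate the $\rho_i$ to projections. Choose a projection $s\le g$ with $\tau(r+s)=\sum\tau(\supp\rho_i)$, so that $\tau(s)\le3\kappa$. Choose partial isometries $u_i$ with $u_i^*u_i=\supp\rho_i$ and $\sum u_iu_i^*=r+s$. The partial isometry $\sum u_i\rho_i^{1/2}$ has initial projection $r$, so it equals $Ur$ for a unitary $U$ of $(r+s)M(r+s)$. The projections $\pi_i=U^*u_iu_i^*U$ form a partition of $r+s$ with $r\pi_ir=\rho_i$. Put
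\[t_i=s\pi_is,\qquad y_i=\Big(\frac{10}{\kappa\alpha_i}\Big)^{1/2}s\pi_ir.\]
Then $\tau(t_i)\le3\kappa\alpha_i$, and both $\lambda\sum y_iy_i^*$ and $\lambda\sum y_i^*y_i$ are at most $10\theta/\kappa\le\varepsilon_1$.

We have $\sum\sqrt{\alpha_i}\,y_i=0$. The left side of item 2 of Proposition \ref{povm} equals $\|\sum s\pi_irn_i\|_2^2$, up to the normalization of the trace. So the matrix $[E(y_i^*y_j)]$ has support $\Omega\otimes f$ and dominates it. Therefore $\sum y_ie_Ny_i^*$ also dominates its support, and Proposition \ref{isom} gives $W$.

The operator $r+W$ is a partial isometry from $r+s$ onto $r+s'$, where $s'=WW^*\le g$. Put $p_i=(r+W)\pi_i(r+W)^*$. These projections form a partition of $r+s'$. Since $E(W\pi_ir)=0$,
\[E(p_i)=b_i+E(Wt_iW^*),\]
and $\|E(Wt_iW^*)\|\le C_1(\lambda+3\kappa\alpha_i)\le4C_1\kappa\alpha_i\le\eta\alpha_i/2$.
\end{proof}

\subsection{Orthonormal unitaries and a Schur-Horn theorem}

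\begin{proof}[Proof of Theorem \ref{unitaries}]
By Theorem \ref{main} there is a partition of the identity with $E(p_l)=1/k$ for $1\le l\le k$. Let $u=\sum_l\exp(2\pi\mathrm il/k)\,p_l$. Then $u^k=1$ and $E(u^j)=0$ for $0<j<k$, so $1,u,\dots,u^{k-1}$ are orthonormal over $N$. Conversely, orthonormal unitaries $u_i$ give mutually orthogonal projections $u_ie_Nu_i^*$ of trace $1/d$ in $M_1$. So there are at most $d$ of them.
\end{proof}

For tuples with finite spectrum, joint majorization is equivalent to the existence of a stochastic matrix as in the next statement, with no lower bound on its entries \cite{MR}. With the lower bound, it gives an exact Schur-Horn theorem for subfactors.

\begin{theorem}
Let $\mathbf S=\sum_{i=1}^k\mathbf s_iP_i$ and $\mathbf A=\sum_{j=1}^m\mathbf a_jQ_j$, where $\mathbf s_i,\mathbf a_j\in\mathbb R^n$, and $(P_i)$ and $(Q_j)$ are partitions of the identity in $M$ and in $N$ respectively. Suppose that there are numbers $d_{ji}\in\{0\}\cup[C/d,1]$ with
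\[\sum_id_{ji}=1,\qquad\sum_j\tau(Q_j)d_{ji}=\tau(P_i),\qquad\sum_id_{ji}\mathbf s_i=\mathbf a_j.\]
Then there is a unitary $U\in M$ with $E(U\mathbf SU^*)=\mathbf A$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{main} to $A_i=\sum_jd_{ji}Q_j$. The resulting projections satisfy $\tau(p_i)=\tau(P_i)$, so $p_i=UP_iU^*$ for a unitary $U\in M$. Then $E(U\mathbf SU^*)=\sum_i\mathbf s_iA_i=\mathbf A$.
\end{proof}

We close with what remains open. By Theorem \ref{main} and section \ref{obs}, the sets $\Lambda_k(M,N)$ of two extremal inclusions of index $d$ can differ only at vectors with an entry in $[1/d,C/d)$. We do not know whether they ever differ there. The vector $(1/d,\dots,1/d)$ is of this kind, and realizing it for $M\subset M_1$ amounts to finding a basis of unitaries for $N\subset M$. Our estimates need $k/d$ to be small, and they do not reach this case.

\end{document}
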